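\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem*{defi}{Definition}
\newtheorem{remark}[thm]{Remark}
\newcommand{\F}{\mathbb{F}}
\newcommand{\zo}{\{0,1\}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\bin}{bin}
\DeclareMathOperator{\Tr}{Tr}

\title{The Message Is the Seed:\\ Strong stuck-at codes at the random coding bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A strong stuck-at code stores a message in $N$ binary cells, $t$ of which are frozen, for a decoder that knows neither the frozen cells nor their number. Con, Gabrys and Yaakobi introduced these codes and showed how to store $N-t-\varepsilon N$ bits with a deterministic encoder running in time $N^{O(1/\varepsilon)}$. We store $N-t-O(\log N)$ bits, for every $t$, in deterministic polynomial time, and we prove that a logarithmic loss is necessary. For $t\le 0.22N$ the same code loses only $2\log N+O(1)$ bits, which matches the bound given by random binning. If $t\le0.22N$ is known to the decoder, we attain the 1974 existence bound of Kuznetsov and Tsybakov up to an additive constant. A second deterministic code runs in time $N\poly(\log N)$ and loses $O(N^{5/6})$ bits for every $t$. The main idea is to let the message supply the randomness of a random code, and to compress the message when the resulting code fails.
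\end{abstract}

\section{Introduction}
We study memories of $N$ binary cells in which $t$ cells are stuck at fixed values. The encoder sees the defects, while the decoder sees only the stored word. At most $N-t$ bits can be stored, and we call the shortfall from $N-t$ the \emph{overhead}. Our goal is to make the overhead as small as possible with efficient deterministic algorithms.

The problem goes back to Kuznetsov and Tsybakov \cite{KT}. For $t$ known to the decoder, they proved by random coding that overhead
\begin{equation}\label{eq:KT}
\Big\lceil\log\ln\Big(2^t\binom Nt\Big)\Big\rceil
\end{equation}
is achievable. This is at most $\log N+O(1)$, but the proof gives no efficient code. Dumer constructed efficient codes with asymptotically optimal redundancy for constant $t$ \cite{Dum89}, and with overhead $o(N)$ and complexity $O(N\log^3N)$ for $t$ linear in $N$ \cite{Dum90}. See \cite{DMG} for recent work on small $t$. Shpilka \cite{Shp} used linear extractors, assuming that $O(\log^3N)$ bits can be sent to the decoder separately. Gabizon and Shaltiel \cite{GS} obtained polylogarithmic overhead without that assumption, using a randomized encoder.

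The closest work to ours is that of Con, Gabrys and Yaakobi \cite{CGY}, who defined \emph{strong} stuck-at codes, in which one decoder serves all values of $t$. For each constant $\varepsilon>0$ they achieved overhead $\varepsilon N$, either with a randomized encoder running in near-linear time or with a deterministic encoder running in time $N^{O(1/\varepsilon)}$.

In this work we reduce the overhead of strong codes to the optimal order $\log N$. For defect fractions up to $0.22$, we match random coding up to an additive constant. Our decoder first reads part of the message and then uses it as the random bits that define the rest of the code. Some messages define a code that fails on the given defects. We show that the encoder can compress such a message, by more bits than it takes to tell the decoder how to decompress it.

Using the input as a source of randomness is an idea of Goldreich and Wigderson \cite{GW}, and ``compress-or-random'' arguments are known from catalytic computation \cite{CLMP}. Our compression uses the reconstruction method of Nisan and Wigderson \cite{NW} and Trevisan \cite{Tre}, together with Zuckerman's extractors \cite{Zuc}.

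The remainder of this section gives the setup, the results and the tools. Section~\ref{sec:exist} bounds the best possible overhead. Section~\ref{sec:clean} constructs a code that sends a short header over a clean channel. Section~\ref{sec:final} contains the final constructions.

\subsection{Problem setup}
As in \cite{CGY}, a \emph{strong stuck-at code} of length $N$ consists of message sets $\cM_t$ and encoders $E_t$ for $t\in[N]$, and a single decoder $D$ defined on $\zo^N$. For every cover word $v\in\zo^N$, every frozen set $\cF\subseteq[N]$ of size $t$ and every $m\in\cM_t$, the word $x=E_t(v,\cF,m)$ must be \emph{consistent}, meaning $x_\cF=v_\cF$, and must satisfy $D(x)=m$.

\begin{defi}
For an integer $r\ge0$, the code has \emph{overhead $r$ at $t$} if $|\cM_t|\ge\lfloor 2^{N-t-r}\rfloor$.
\end{defi}

Nothing is required when fewer than $r$ cells are free. A code with overhead $r$ at every $t$ is $(r/N)$-gapped in the terminology of \cite{CGY}.

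\subsection{Our results}
All statements are for sufficiently large $N$, and all implied constants in the theorems are absolute. We first determine the optimal overhead up to a factor of two.

\begin{thm}\label{thm:exist}
There is a strong stuck-at code with overhead $\lceil2\log N\rceil+1$ at every $t$. Any strong stuck-at code with overhead $r$ at every $t\le0.22N$ has $r\ge\log N+\log\log N-O(1)$.
\end{thm}

Our main theorem is an explicit counterpart.

\begin{thm}\label{thm:main}
There is a strong stuck-at code, with deterministic encoding and decoding in time $\poly(N)$, whose overhead is
\begin{enumerate}
\item $O(\log N)$ at every $t$, and
\item $\log N+\log\log\binom Nt+O(1)\le2\log N+O(1)$ at every $t\le0.22N$.
\end{enumerate}
\end{thm}

The term $\log N$ in the second item pays for telling the decoder $t$. Without it we obtain \eqref{eq:KT} up to an additive constant.

\begin{thm}\label{thm:KT}
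If $1\le t\le0.22N$ and the decoder knows $t$, then $N-t-\log\log\binom Nt-O(1)$ bits can be stored, with deterministic encoding and decoding in time $\poly(N)$.
\end{thm}

The polynomials in these two theorems have large degree. The last result has a larger overhead but runs in near-linear time.

\begin{thm}\label{thm:fast}
There is a strong stuck-at code with overhead $O(N^{5/6})$ at every $t$, and with deterministic encoding and decoding in time $N\poly(\log N)$.
\end{thm}

Theorem~\ref{thm:fast} improves both the randomized and the deterministic construction of \cite{CGY}. Theorem~\ref{thm:main} gives $\varepsilon$-gapped codes already at length $O(\varepsilon^{-1}\log\varepsilon^{-1})$, which is the optimal order by Theorem~\ref{thm:exist}.

We leave two questions open. The first is whether random coding can be matched efficiently, up to an additive constant, for all $t$ (see Remark~\ref{rem:range}). The second is the optimal coefficient of $\log N$, which lies between $1$ and $2$ (see Remark~\ref{rem:CA}).

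\subsection{Preliminaries}
Logarithms are to base $2$, $\Lambda=\lceil\log N\rceil$, and $\circ$ denotes concatenation. We write $\cS=[N]\setminus\cF$ for the set of free cells, $k=|\cS|$, and $\F_2^{\cS}$ for the space of vectors supported on $\cS$. All matrices are binary.

A matrix $A$ with $a$ rows is \emph{onto on} a subspace $V$ if $AV=\F_2^a$. Equivalently, no nontrivial combination of its rows vanishes on $V$. If $A$ is onto on $V$ and $A'$ is onto on $V\cap\ker A$, then the matrix obtained by stacking $A$ and $A'$ is onto on $V$. If $A$ is onto on $\F_2^\cS$, then Gaussian elimination finds a consistent $x$ with any prescribed value of $Ax$.

An object has a \emph{description of $b$ bits given $X$} if a fixed deterministic polynomial-time algorithm maps the object and $X$ to $b$ bits, and another recovers the object from these bits and $X$. All our descriptions and headers can be parsed from left to right, so they may be padded with zeros.

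We use the following known results. All the algorithms in them are deterministic.
\begin{description}
\item[(T1) Binary codes.] For every $R<1$ there is $\eta>0$ such that, for all large $b$, a $\lceil Rb\rceil\times b$ generator matrix of a code of distance greater than $\eta b$ can be constructed in time $\poly(b)$ (by concatenation; see \cite{Jus}). This matrix keeps full row rank after the deletion of at most $\eta b$ columns.
\item[(T2) Codes of large distance \cite{ABNNR}.] For every $\eta>0$ there are a constant $q$ and codes $\zo^b\to[q]^{O(b)}$ of relative distance at least $1-\eta$, encodable in time $\poly(b)$.
\item[(T3) Expanders \cite{GG}.] For every $\lambda>0$ there is a constant $\Delta$ such that, for every square $b$, one can construct in time $\poly(b)$ permutations $\pi_1,\dots,\pi_\Delta$ of $[b]$ for which the map $f\mapsto\frac1\Delta\sum_if(\pi_i(\cdot))$ has $\ell_2$-norm at most $\lambda$ on functions of mean zero.
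\item[(T4) Designs \cite{NW,Tre}.] For every constant $\gamma>0$ and every $\sigma=O(\log n)$, one can construct in time $\poly(n)$ a family of $n$ sets of size $\sigma$, in a universe of size $O(\log n)$, any two of which share at most $\gamma\log n$ elements.
\item[(T5) List decoding \cite{Sud,RR}.] Given $\cP\subseteq\F_Q^2$ and $n\ge1$, one can list in time $\poly(Q,n)$ all polynomials of degree at most $n$ whose graph contains more than $\sqrt{2n|\cP|}$ points of $\cP$.
\item[(T6) Linear degree extractors \cite{Zuc}.] For all constants $\alpha,\delta,\epsilon>0$ there are polynomial-time extractors for $n$-bit sources of min-entropy $\delta n$, with error $\epsilon$, output length at least $(1-\alpha)\delta n$, and $O(n)$ possible seeds.

We take $\alpha=1/2$, $\delta=1/1000$ and $\epsilon=1/4$. This gives $\Ext:\zo^{2000s}\times[O(s)]\to\zo^s$ such that, for every $Y\subseteq\zo^s$ of density at least $1/2$, fewer than $2^{2s}$ inputs $c$ have $\Ext(c,j)\notin Y$ for all $j$.
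\end{description}

The next claim is a form of the small-bias construction of \cite{AGHP}. Its proof is in the appendix.

\begin{claim}\label{clm:bias}
For $0\le b\le\lceil7\log n\rceil$ there are $b\times n$ matrices $M_b(u)$, indexed by strings $u$ of length $2\lceil16\log n\rceil$ and computable in time $\poly(n)$, such that every subspace $V\subseteq\F_2^n$ satisfies
\[
\Pr_u[M_b(u)\text{ is not onto on }V]\le2^{b-\dim V}+n^{-7}.
\]
\end{claim}

\section{Existential result and lower bound}\label{sec:exist}
In this section we prove Theorem~\ref{thm:exist}. The upper bound is the binning argument of \cite{CGY} with sharper parameters. For the lower bound, call a subset of $\zo^N$ \emph{$t$-universal} if its projection to any $t$ coordinates is all of $\zo^t$. Let $c(t,N)$ be the least size of such a set.

\begin{proof}[Proof of Theorem~\ref{thm:exist}]
Let $r=\lceil2\log N\rceil+1$. Choose the values $D(x)$ independently, taking each binary string $m$ of length less than $N$ with probability $2^{-|m|}/N$. Fix $t\le N-r$ frozen cells, their values, and a message $m$ of length $N-t-r$. The probability that no consistent word decodes to $m$ is at most $\exp(-2^r/N)\le e^{-2N}$. There are at most $3^N2^N<e^{2N}$ such choices, so some decoder works for all of them.

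For the lower bound we may assume $r\le N/2$. Let $I$ be the set of integers in $[0.1N,0.22N]$, and let $\kappa=\min_{t\in I}c(t,N)/2^t$. If $m\in\cM_t$, then $D^{-1}(m)$ is $t$-universal. Using the largest such $t\in I$, we get
\[
|D^{-1}(m)|\ge\frac\kappa2\sum_{t\in I:\ m\in\cM_t}2^t .
\]
Summing over $m$ gives $2^N\ge\frac\kappa2\sum_{t\in I}|\cM_t|2^t\ge\frac\kappa2|I|2^{N-r}$. Hence
\begin{equation}\label{eq:kraft}
r\ge\log N+\log\kappa-O(1).
\end{equation}
In a $t$-universal set, consider the words with a given prefix of length $t-2$. Any two of the other $N-t+2$ coordinates differ in one of these words, so there are at least $\log(N-t+2)$ of them. Thus $\kappa\ge\frac14\log(N/2)$, which completes the proof.
\end{proof}

\begin{remark}\label{rem:CA}
By \eqref{eq:kraft}, overhead $(2-\delta)\log N$ at every $t\le0.22N$ would give $c(t,N)=O(2^tN^{1-\delta})$ for some $t\in I$. The probabilistic bound in this range is $O(2^tN)$. So any improvement of the coefficient $2$ in Theorem~\ref{thm:main}, even by an inefficient code, would improve that bound for covering arrays by a power of $N$.
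\end{remark}

\section{Construction with a clean header}\label{sec:clean}
In this section the encoder may send the decoder a short \emph{header} that is unaffected by defects.

\begin{thm}\label{thm:clean}
There is an integer constant $C_1$ such that the following holds for all large $k$ and all $N\le2^k$. In a memory of $N$ cells of which $k$ are free, any message of $k$ bits can be stored using a header of at most $C_1\log k$ bits. The decoder is given only the stored word and the header. Both algorithms are deterministic and run in time $N\poly(k)$.
\end{thm}

\paragraph{Comparison with earlier work.} The corresponding construction in \cite{CGY} has a header of $O(\varepsilon^{-1}\log N)$ bits and gives up $\varepsilon N$ bits of the memory. Small lists of matrices, one of which has full rank on any given subspace, are studied in \cite{GRSZ,CDG}. The lossless lists of polynomial size in those papers use fields that grow with the rank. We work over $\F_2$ and let the list depend on the message.

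\subsection{Matrices generated by the message}
The following lemma drives both this section and the next. Its first step is a linear-algebraic version of the extractors of \cite{Tre,RRV}, and its second step follows the reconstruction proof of \cite{Tre}.

\begin{lemma}\label{lem:gen}
For large $n$ there is $s=s(n)=\Theta(\log n)$ with the following property. For $0\le a\le n$, every string $z$ of at most $n$ bits and every $y\in\zo^s$, there is an $a\times n$ matrix $A^a_z(y)$ computable in time $\poly(n)$. For a subspace $V\subseteq\F_2^n$ with $\dim V>a$, call $z$ \emph{good for $(V,a)$} if
\[
\Pr_y[A^a_z(y)\text{ is not onto on }V]\le2^{a-\dim V}+2/n.
\]
Then, for every such $V$:
\begin{enumerate}
\item[(i)] If $z$ is not good for $(V,a)$, it has a description of $\lfloor n^{1/10}\rfloor$ bits given $(V,a)$.
\item[(ii)] One can find in time $\poly(n)$ an $a\times n$ matrix that is onto on $V$, and a \emph{name} of $\lfloor n^{1/10}\rfloor$ bits for it. The matrix can be computed from $n$, $a$ and its name in time $\poly(n)$.
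\end{enumerate}
\end{lemma}

\begin{proof}
Put $\gamma=1/30$, $c_0=\lceil7\log n\rceil$ and $a_0=\min(a,c_0)$.

\emph{Step 1: a matrix built from a few short seeds.} We split the first $R_1=a-a_0$ rows into batches. While $R_j>0$, batch $j$ has $b_j=\lceil R_jn^{-\gamma}\rceil$ rows, and $R_{j+1}=R_j-b_j$. The number of batches is $d\le n^\gamma\ln n+1$.

Take a design $I_1,\dots,I_n\subseteq[\sigma]$ from (T4), with $\sigma=O(\log n)$, whose set size is the seed length in Claim~\ref{clm:bias}. For $u\in\zo^\sigma$, let $B_j(u)$ be the matrix with rows $M_1(u_{I_1}),\dots,M_1(u_{I_{b_j}})$. Given any $u_1,\dots,u_{j-1}$, define
\[
V_j=V\cap\bigcap_{i<j}\ker B_i(u_i),\qquad
\cB_j(u_1,\dots,u_{j-1})=\{u: B_j(u)\text{ is not onto on }V_j\}.
\]
For $j\le d$ we have $\dim V_j\ge R_j+c_0$. We claim that
\begin{equation}\label{eq:bad}
|\cB_j(u_1,\dots,u_{j-1})|\le2n^{-6}\,2^\sigma .
\end{equation}
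Consider row $i$ of $B_j(u)$, and fix the bits of $u$ outside $I_i$. As the other bits vary, each earlier row takes at most $n^\gamma$ values. Altogether there are at most $(b_j-1)n^\gamma<R_j$ such values, so their common kernel $V'$ in $V_j$ has dimension at least $c_0+1$. If row $i$ agrees on $V_j$ with a combination of earlier rows, it vanishes on $V'$. Since $V'$ does not depend on $u_{I_i}$, Claim~\ref{clm:bias} bounds the probability of this by $2n^{-7}$. A union bound over $i$ proves \eqref{eq:bad}.

Stack $B_1(u_1),\dots,B_d(u_d)$ and $M_{a_0}(u_0)$. If $u_j\notin\cB_j(u_1,\dots,u_{j-1})$ for all $j$, then $\dim V_{d+1}-a_0=\dim V-a$. The stack is then onto on $V$ for all but a fraction
\begin{equation}\label{eq:last}
2^{a-\dim V}+n^{-7}<1
\end{equation}
of the seeds $u_0$. We can therefore choose $u_1,\dots,u_d,u_0$ one at a time by exhaustive search. These $O(n^\gamma\log^2n)$ bits form the name required in (ii).

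\emph{Step 2: seeds taken from $z$.} Identify $\zo^\sigma$ with $\F_Q$, where $Q=2^\sigma$, and put $f_z(X)=\sum_iz_iX^{i-1}$. Take a second design $J_1,\dots,J_n$ from (T4), with set size $\sigma$. Let $y=(y',u_0)$, where $y'$ has one bit for each element of the universe of this design. Define $A^a_z(y)$ to be the stack above with $u_j=f_z(y'_{J_j})$.

Suppose that $z$ is not good. By \eqref{eq:last}, for more than a $1/n$ fraction of the strings $y'$, some $u_j$ lies in $\cB_j(u_1,\dots,u_{j-1})$. Hence there are an index $j$ and a setting of $y'$ outside $J_j$ for which this holds for more than $Q/n^2$ values of $\xi=y'_{J_j}$. We find them by exhaustive search. Under this setting each $u_i$ with $i<j$ depends only on the bits of $\xi$ in $J_i\cap J_j$. So the function $u_i(\xi)$ has a table of at most $n^\gamma\sigma$ bits.

From $V$, $a$, $j$ and these tables one can compute
\[
\cP=\{(\xi,u):u\in\cB_j(u_1(\xi),\dots,u_{j-1}(\xi))\}.
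\]
By \eqref{eq:bad}, $\sqrt{2n|\cP|}\le2Qn^{-5/2}\le Q/n^2$. Thus $f_z$ appears in the list produced by (T5). The description consists of $j$, the tables, the position of $f_z$ in the list, and $|z|$. Its length is $O(n^{2\gamma}\log^2n)=o(n^{1/10})$, which proves (i).
\end{proof}

\subsection{Encoding and decoding algorithms}
To use Lemma~\ref{lem:gen}(i), the encoder must also tell the decoder $V$, and this has to cost fewer bits than $z$ has. We therefore divide the task into $O(\log k)$ smaller tasks, each involving a subspace with a short description.

\paragraph{Notation.} Let $\eta$ be given by (T1) for $R=1/2$, and put $\zeta=\eta/48$. Let $P$ be the least power of two with $P\ge200\zeta^{-1}\log k$. Let $b$ be the power of two with $6/\eta\le k/(Pb)<12/\eta$. Set
\[
n=k^4,\qquad Z=Pb/4>\zeta k,\qquad w=\Big\lfloor\sqrt{\zeta k/(100P)}\Big\rfloor .
\]
Write the message as $m=z_1\circ z_2\circ z_3\circ m'$, where each $z_j$ has $\lfloor Z/3\rfloor$ bits.

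\paragraph{Algorithm 1 (encoding with a header).}
\begin{enumerate}
\item \emph{Fold.} Find a prime $p\le n$ modulo which the free positions are distinct. Replace the memory by the parities of its $p$ residue classes, followed by $n-p$ frozen zeros. This memory has exactly $k$ free cells, each controlled by one original free cell. From now on $x$ and $\cS$ refer to it.

\item \emph{Hash.} In a pairwise independent family of size $\poly(n)$, find $\tau:[n]\to[P]\times[b]$ with the following two properties. Call the preimage of a point a \emph{bucket}, and the preimage of $\{i\}\times[b]$ \emph{part $i$}. The numbers $k_i$ of free cells in the parts satisfy
\begin{equation}\label{eq:bal}
\sum_i(k_i-k/P)^2\le3k,
\end{equation}
and there are $P/2$ parts, which we \emph{mark}, in each of which at most $\eta b$ buckets have no free cell.

\item \emph{Make room for the seeds.} For each marked part, multiply the vector of its $b$ bucket parities by the $(b/2)\times b$ matrix of (T1). Together these products define a matrix $G$ with $Z$ rows, which is onto on $\F_2^\cS$. Write
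\[
V=\F_2^\cS\cap\ker G=V_1\oplus\dots\oplus V_P,
\]
where $V_i$ is supported on part $i$. Put $a_i=w(\lfloor\dim V_i/w\rfloor-1)$. Place $k$, $p$, $\tau$, the marks and the numbers $a_i$ in the header.

\item \emph{Search.} Perform three rounds of exhaustive search. If a round fails, go to Step 6.
\begin{itemize}
\item Round 1. Find $y_1$ such that $A_i=A^{a_i}_{z_1}(y_1)$ is onto on $V_i$ for every $i$. Put $K_i=V_i\cap\ker A_i$, so that $w\le\dim K_i<2w$.
\item Round 2. Find $y_2$ such that $A^{n-3w}_{z_2}(y_2)$ is onto on $K_i^\perp$ for every $i$. By Gaussian elimination, compute a $3w\times n$ matrix $T$ whose kernel is the row space of this matrix.
\item Round 3. Let $V^*=TK_1\times\dots\times TK_P\subseteq\F_2^{3wP}$, padded with zeros to length $n$, and let $k^*=\dim V^*$. Find $y_3$ such that $A^*=A^{k^*-1}_{z_3}(y_3)$ is onto on $V^*$.
\end{itemize}

\item \emph{Store the message.} Let $x^{(i)}$ be $x$ with the cells outside part $i$ set to zero. Find a consistent $x$ for which
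\begin{equation}\label{eq:read}
Gx\circ A_1x^{(1)}\circ\dots\circ A_Px^{(P)}\circ A^*(Tx^{(1)},\dots,Tx^{(P)})
\end{equation}
is the first $k-1$ bits of $m$. Add a flag $0$, the seeds $y_1,y_2,y_3$ and the last bit of $m$ to the header, and stop.

\item \emph{Store a compressed message.} Compute a description $\tilde m$ of $m$, given the header, of at most $(1-\zeta/5)k$ bits, as explained below. By Lemma~\ref{lem:gen}(ii), find a matrix $A$ with $k-Z-1$ rows that is onto on $V$, and let $\omega$ be its name. Find a consistent $x$ with $Gx\circ Ax=\omega\circ\tilde m\circ0\cdots0$. Add a flag $1$ to the header.
\end{enumerate}

\paragraph{Algorithm 2 (decoding with a header).} Fold the stored word and compute $Gx$. If the flag is $0$, read $z_1,z_2,z_3$ from $Gx$, compute the matrices $A_i$, $T$ and $A^*$, evaluate \eqref{eq:read}, and append the last message bit from the header. If the flag is $1$, read $\omega$ from $Gx$, compute $A$, read $\tilde m$, and recover $m$ from it.

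\subsection{Analysis}
\begin{proof}[Proof of Theorem~\ref{thm:clean}]
\emph{Steps 1--3 are possible.} A difference of two free positions has at most $\log N\le k$ prime factors. So fewer than $k^3$ primes are excluded, and there are more than $k^3$ primes below $k^4$.

For a random $\tau$, the left side of \eqref{eq:bal} has expectation at most $k$. By Chebyshev's inequality, a given bucket has no free cell with probability at most $Pb/k\le\eta/6$. By Markov's inequality, some $\tau$ satisfies \eqref{eq:bal} and leaves at most an $\eta/2$ fraction of all buckets without a free cell. At least half the parts can then be marked.

We have $\dim V_i=k_i-g_i$, where $g_i=b/2$ for a marked part and $g_i=0$ otherwise. By \eqref{eq:bal}, $k/(2P)\le\dim V_i\le k_i\le2k/P$ for large $k$. In particular $a_i\ge0$.

\emph{Header length.} We specify $a_i$ by writing $\lfloor(k_i-g_i)/w\rfloor-\lfloor(k/P-g_i)/w\rfloor$ in unary, with a sign. By \eqref{eq:bal} and the Cauchy--Schwarz inequality, this takes
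\[
O\Big(P+\frac1w\sum_i|k_i-k/P|\Big)=O\big(P+\sqrt{3kP}/w\big)=O(P)=O(\log k)
\]
bits in total. The other fields also take $O(\log k)$ bits.

\emph{Successful rounds.} If Round 2 succeeds, then $T$ is injective on each $K_i$. Indeed, a nonzero vector in $K_i\cap\ker T$ would be a nontrivial combination of the rows of $A^{n-3w}_{z_2}(y_2)$ that vanishes on $K_i^\perp$. Hence $k^*=\sum_i\dim K_i=k-Z-\sum_ia_i$, which the decoder can compute from the header.

If all rounds succeed, the map \eqref{eq:read} therefore has $k-1$ output bits. It is onto on $\F_2^\cS$, because $G$ is onto on $\F_2^\cS$, the matrices $A_i$ together are onto on $V$, and the last component is onto on $\bigoplus_iK_i$. So Step 5 is possible and is decoded correctly.

\emph{A failed round.} Suppose that Round $j$ fails. Since $P(2^{-w}+2/n)<1$ and $1/2+2/n<1$, the string $z_j$ is not good for one of the subspaces and row counts used in that round. The encoder finds this subspace by exhaustive search and describes it as follows.

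In Round 1 or 2, it gives $i$ and the list of free cells of part $i$, and in Round 2 also $y_1$. With the header these determine $V_i$, and in Round 2, together with $z_1$, they determine $K_i^\perp$. The list takes at most $(2k/P)\cdot5\log k\le0.05\zeta k$ bits. In Round 3, it gives $2w$ spanning vectors for each $TK_i$, which takes $6w^2P\le0.06\zeta k$ bits.

Let $\tilde m$ consist of $j$, the message with $z_j$ removed, this description of the subspace, and the description of $z_j$ from Lemma~\ref{lem:gen}(i). Then $m$ can be recovered from $\tilde m$ and the header, and
\[
|\tilde m|\le k-\zeta k/3+0.06\zeta k+k^{0.4}+O(\log k)\le(1-\zeta/5)k .
\]
Finally $|\omega|\le k^{0.4}\le Z$ and $|\omega|+|\tilde m|\le k-1$. So Step 6 is possible and is decoded correctly.

\emph{Running time.} Folding and unfolding take time $N\poly(k)$. Everything else takes time $\poly(k)$.
\end{proof}

\section{Final constructions}\label{sec:final}
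We now remove the clean header and prove Theorems~\ref{thm:main}, \ref{thm:KT} and~\ref{thm:fast}.

\subsection{Auxiliary claims}
The two claims below are proved in the appendix. The first stores a header in $O(\log N)$ free cells whose positions the decoder does not know. It builds on the use of weights modulo an integer in \cite{CGY}, and on the storage of a seed by a zero-error disperser in \cite{GS}.

\begin{claim}\label{clm:head}
For every integer constant $C\ge1$ there is $r_0=O(\log N)$, and for each $L\le N$ a map $\phi:\zo^L\to\zo^{C\Lambda}$, with the following property. Given any word, any $r_0$ of its positions and any target value, one can change the word in those positions so that $\phi$ takes the target value and the weight is odd. This operation and the evaluation of $\phi$ take deterministic time $L\poly(\log N)$.
\end{claim}

When there are few defects, most of the message can be stored by one of constantly many linear maps. Each row of such a map uses exactly one dimension of $\F_2^\cS$, so the unused dimensions remain available.

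\begin{claim}\label{clm:const}
There are a constant $h_0$, an $h_0\times N$ matrix $G_0$ whose first row is all ones, and $\lfloor0.775N\rfloor\times N$ matrices $G^{(e)}$ for $e\in\zo^{h_0-1}$, all computable in time $\poly(N)$, with the following property. If $|\cS|\ge0.78N$, then for some $e$ the stack of $G_0$ and $G^{(e)}$ is onto on $\F_2^\cS$.
\end{claim}

The next lemma is the source of the sharp bound. It shrinks the family of Lemma~\ref{lem:gen} to $O(W)$ matrices, and saves $W$ bits whenever all of them fail. From here on,
\[
Z=1000\lfloor0.00077N\rfloor=0.77N-O(1).
\]

\begin{lemma}\label{lem:short}
There is a constant $C_2$ such that the following holds for all integers $0\le a\le N$ and $\log N\le W\le0.761N$. From $z\in\zo^Z$ one can compute in time $\poly(N)$ a list $\cL(z)$ of at most $C_2W$ matrices of size $a\times N$. If $\dim V\ge a+2$ and no matrix in $\cL(z)$ is onto on $V$, then $z$ has a description of $Z-W$ bits given $(V,a,W)$.
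\end{lemma}

\begin{proof}
Use Lemma~\ref{lem:gen} with $n=N$, and let $s=s(N)$. Divide $z$ into $1000$ segments of length $g=Z/1000$, and let $z^{(i)}$ consist of the first $i$ segments. At the start of each segment take
\[
J=\min\big(\lceil W/(2000s)\rceil,\ \lfloor g/(2000s)\rfloor\big)
\]
disjoint \emph{chunks} of $2000s$ bits. The list consists of the matrices $A^a_{z^{(i)}}(\Ext(c,j))$, for all $i\in[1000]$, all chunks $c$ and all seeds $j$ of (T6). Its size is $O(Js)=O(W+\log N)=O(W)$.

Suppose that none of them is onto on $V$. Let $i$ be the least index for which $z^{(i)}$ is good for $(V,a)$, and let $i=1000$ if there is none. The description begins with $i$, in ten bits. If $i>1$, it continues with the description of $z^{(i-1)}$ from Lemma~\ref{lem:gen}(i). Next comes segment $i$, unchanged. At this point $z^{(i)}$ can be recovered, and with it the set
\[
Y=\{y:A^a_{z^{(i)}}(y)\text{ is onto on }V\}.
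\]
If $i<1000$, then $Y$ has density at least $3/4-2/N\ge1/2$. Every chunk $c$ has $\Ext(c,j)\notin Y$ for all $j$. By (T6), fewer than $2^{2s}$ strings have this property, and they can be enumerated in time $\poly(N)$. We write out the remaining segments with each chunk replaced by its $2s$-bit position in this enumeration.

Each segment after the $i$th saves $1998sJ$ bits. Each segment before the $i$th saves $g\ge1998sJ+g/1000$ bits, and the surplus $g/1000$ pays for the description of $z^{(i-1)}$. The total saving is therefore at least $999\cdot1998sJ-10$. If $2000sJ\ge W$, this exceeds $W$. Otherwise $2000sJ>g-2000s$, and the saving is at least $0.998Z-O(\log N)>0.761N\ge W$.
\end{proof}

\subsection{Encoding and decoding algorithms}
The encoder has two cases, which the decoder tells apart by the parity of the stored word. Take $\phi$ and $r_0$ from Claim~\ref{clm:head} with $C=C_1+1$.

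For $1\le t\le0.22N$, put
\[
W=\Big\lceil\log\binom Nt\Big\rceil,\qquad h=\lceil\log(C_2W)\rceil,\qquad \ell=N-t-h_0-\Lambda-h-3,\qquad a=\ell-Z,
\]
and let $\cM_t=\zo^\ell$. For $t>0.22N$, let $\cM_t=\zo^{k-r_0}$ if $k\ge r_0+\Lambda$, and let $\cM_t$ be empty otherwise.

\paragraph{Algorithm 3 (encode).} If $t\le0.22N$, write $m=z\circ m'$ with $|z|=Z$ and $|m'|=a$, and proceed as follows.
\begin{enumerate}
\item Find $e$ as in Claim~\ref{clm:const}. Let $G$ consist of the first $\Lambda+1+h+Z$ rows of $G^{(e)}$, and put $V=\F_2^\cS\cap\ker G_0\cap\ker G$.
\item If some matrix $A$ in $\cL(z)$ is onto on $V$, let $j$ be its position in the list. Put
\[
u=\bin(t)\circ0\circ\bin(j)\circ z,
\]
where $t$ and $j$ are written with $\Lambda$ and $h$ bits.
\item Otherwise, let $\tilde z$ be the description of $z$ from Lemma~\ref{lem:short}. Let $\bin(\cF)$ be the $W$-bit lexicographic rank of $\cF$ among the $t$-subsets of $[N]$. Put
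\[
u=\bin(t)\circ1\circ0^h\circ\bin(\cF)\circ\tilde z .
\]
Let $A$ be the projection to the first $a$ pivot coordinates of the reduced echelon basis of $V$.
\item Output a consistent $x$ with $G_0x=0\circ e$, $Gx=u$ and $Ax=m'$.
\end{enumerate}
If $t>0.22N$, let $i$ be the position of the $r_0$th free cell. Store $m$ in the cells after $i$ by Algorithm 1. Then change the first $r_0$ free cells so that the whole word $x$ has odd weight and $\phi(x)$ consists of $i$ and the header.

\paragraph{Algorithm 4 (decode).} If $x$ has odd weight, read $i$ and the header from $\phi(x)$, and run Algorithm 2 on the cells after $i$. Otherwise proceed as follows.
\begin{enumerate}
\item Read $e$ from $G_0x$. Read $t$, and then the rest of $u$, from $G^{(e)}x$.
\item If the flag in $u$ is $0$, read $j$ and $z$, and let $A$ be the $j$th matrix of $\cL(z)$.
\item If the flag is $1$, read $\cF$, compute $V$ and $A$, and recover $z$ from $\tilde z$.
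\item Output $z\circ Ax$.
\end{enumerate}

\subsection{Analysis}
\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:KT}]
First let $1\le t\le0.22N$. The binary entropy function satisfies $H(0.22)<0.7602$, so $\log N\le W\le0.761N$. Also $a\ge0$ and $\Lambda+1+h+Z\le\lfloor0.775N\rfloor$. By Claim~\ref{clm:const}, the stack of $G_0$ and $G$ is onto on $\F_2^\cS$. Hence
\[
\dim V=N-t-h_0-(\Lambda+1+h+Z)=a+2,
\]
and Lemma~\ref{lem:short} applies. In both Steps 2 and 3 of the encoder, $u$ has $\Lambda+1+h+Z$ bits and $A$ is onto on $V$. So the system in Step 4 has a consistent solution. This solution has even weight, because the first row of $G_0$ is all ones.

The decoder thus reads $e$ and $u$ correctly. For either value of the flag it obtains the encoder's $z$ and $A$, and outputs $m$. The overhead is
\[
h_0+\Lambda+h+3=\log N+\log\log\binom Nt+O(1).
\]

Now let $t>0.22N$ and $k\ge r_0+\Lambda$. There are $k-r_0\ge\log N$ free cells after position $i$, so Theorem~\ref{thm:clean} applies. The position $i$ and the header fit in $(C_1+1)\Lambda$ bits, and writing them changes no cell after $i$. Thus decoding is correct. The code has overhead $r_0+\Lambda=O(\log N)$ at every $t>0.22N$, since nothing is required when $k<r_0+\Lambda$.

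Every step runs in deterministic polynomial time. This proves Theorem~\ref{thm:main}. If the decoder knows $t\le0.22N$, omit $\bin(t)$ and the corresponding $\Lambda$ rows of $G$, and lengthen the message by $\Lambda$ bits. The same argument then proves Theorem~\ref{thm:KT}.
\end{proof}

\begin{remark}\label{rem:range}
Step 3 of Algorithm 3 writes the entire frozen set into the memory. For $t=\rho N$ this requires $H(\rho)<1-\rho$, that is, $\rho<0.227\ldots$. This is the reason for the constant $0.22$. Algorithm 1 avoids the restriction by describing only a small part of the problem, at the cost of a constant factor in the overhead.
\end{remark}

\subsection{Near-linear time}
For Theorem~\ref{thm:fast} we use Ar\i kan's polar transform \cite{Ari}, which was applied to write-once memories in \cite{BS}. The encoder chooses how cells are paired, and this forces polarization for every frozen set. The resulting header is stored in a linked list of blocks, as the message is in \cite{CGY}.

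\begin{proof}[Proof of Theorem~\ref{thm:fast}]
We first store one bit per free cell using a clean header of $O(N^{0.83}\log N)$ bits.

\emph{The transform.} Pad the memory with frozen zeros to a length $n<2N$ that is a power of two. Consider a memory with halves $x',x''$ in which a fraction $p$ of the cells is free. For a cyclic shift $s$, pair $x'_i$ with $x''_{i+s}$, and define two child memories of half the length. The first has cells $x'_i+x''_{i+s}$, declared free if at least one cell of the pair is free. The second has cells $x'_i$, declared free if both are free.

If the halves have free fractions $p'$ and $p''$, then the free fraction of the second child, averaged over $s$, is $p'p''\le p^2$. Choose a shift for which it is at most $p^2$. One fast convolution finds such a shift. Repeat in both children, down to depth $d=\lceil0.83\log n\rceil$.

\emph{Encoding and decoding.} We fill a memory recursively, given the values of its frozen cells. At a leaf, put the next message bits in the free cells. At an internal node, the frozen values of the first child are known, so fill that child first. All the sums $x'_i+x''_{i+s}$ are now fixed. This determines $x'_i$ for every pair that contains a frozen cell, so the frozen values of the second child are known. Fill the second child. The two children determine a consistent word for their parent.

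The leaves together have as many free cells as the root. The header lists all shifts and, for each leaf, the smaller of its free set and its frozen set, indicating which. The decoder recomputes the leaves and reads their free cells. Both algorithms take time $N\poly(\log N)$.

\emph{Header length.} Let $f(p)=\sqrt{p(1-p)}$. The children of a node have free fractions $p\pm\delta$ with $\delta\ge p(1-p)$. By concavity and then the Cauchy--Schwarz inequality,
\[
f(p-\delta)+f(p+\delta)\le f(p^2)+f(2p-p^2)=f(p)\Big(\sqrt{p(1+p)}+\sqrt{(1-p)(2-p)}\Big)\le\sqrt3\,f(p).
\]
So the average of $f$ over the leaves is at most $(\sqrt3/2)^d\le n^{-0.17}$. Since $\min(p,1-p)\le f(p)$, the header lists at most $n^{0.83}$ positions. The tree has $O(n^{0.83})$ nodes, so the header has $O(N^{0.83}\log N)$ bits.

\emph{Storing the header.} Take $\phi$ and $r_0$ from Claim~\ref{clm:head} with $C=2$, and let $J=\lceil N^{5/6}/\Lambda\rceil$. We may assume $k\ge r_0(J+1)$. Cut off consecutive initial intervals $I_0,\dots,I_J$, each with exactly $r_0$ free cells. Store $k-r_0(J+1)$ message bits by the scheme above, treating the cells of these intervals as frozen zeros.

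Pad the header and split it into $J$ pieces of $\Lambda$ bits. For $1\le j\le J$, make $\phi(x_{I_j})$ hold the $j$th piece and, if $j<J$, the right endpoint of $I_{j+1}$. Finally, use the free cells of $I_0$ to make $\phi(x)$ hold the right endpoints of $I_0$ and $I_1$. The decoder starts from $\phi(x)$ and follows these pointers. The intervals are disjoint, so this takes time $N\poly(\log N)$. The overhead is $r_0(J+1)=O(N^{5/6})$.
\end{proof}

\appendix
\section{Appendix: deferred proofs}

\begin{proof}[Proof of Claim~\ref{clm:bias}]
Let $Q=2^{\lceil16\log n\rceil}$, and fix $\theta_1,\dots,\theta_b\in\F_Q$ linearly independent over $\F_2$. For $u=(\alpha,\beta)\in\F_Q^2$, define
\[
(M_b(u)x)_j=\Tr\big(\theta_j\beta\,x(\alpha)\big),\qquad\text{where }x(\alpha)=\sum_ix_i\alpha^{i-1}.
\]
A nontrivial combination of the rows is $x\mapsto\Tr(\theta\beta\,x(\alpha))$ for some $\theta\ne0$. It vanishes on $V$ with probability
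\[
\mathbb E_{\alpha,\beta}\,\mathbb E_{x\in V}(-1)^{\Tr(\theta\beta x(\alpha))}=\Pr_{x\in V,\,\alpha}[x(\alpha)=0]\le2^{-\dim V}+n/Q .
\]
Sum over the fewer than $2^b\le2n^7$ combinations.
\end{proof}

\begin{proof}[Proof of Claim~\ref{clm:head}]
Put $a=C_1+9$. We first store $a\log\log N$ bits, and then use them as the header in Theorem~\ref{thm:clean}.

Apply (T2) with $\eta=1/(8(a+1)^2)$ to give each position in $[N]$ a codeword in $[q]^\nu$, where $\nu=O(\log N)$. Each coordinate $j\in[\nu]$ colors the positions with $q$ colors. Let $M$ be the least power of two with $M\ge\max(2\nu q^a,\log N)$, and put $r_1=2qM=O(\log N)$.

Let $\cS_1$ be any set of $r_1$ positions. Two independent uniform elements of $\cS_1$ have the same color under a random $j$ with probability at most $\eta+1/r_1\le2\eta$. So for some $j$, no color takes more than a fraction $\sqrt{2\eta}=1/(2(a+1))$ of $\cS_1$. Colors that occur fewer than $M$ times in $\cS_1$ account for at most half of it. Hence there are $a+1$ colors $\chi_0,\dots,\chi_a$ that each occur at least $M$ times in $\cS_1$.

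Control of $M$ cells in a set suffices to give the weight of that set any residue modulo $M$. We store $a\log M\ge a\log\log N$ bits as the weights modulo $M$ of the color classes $\chi_1,\dots,\chi_a$. We then use the cells of $\cS_1$ of color $\chi_0$ to make the total weight modulo $M$ an odd number that names $(j,\chi_1,\dots,\chi_a)$. There are enough odd residues, since $M/2\ge\nu q^a$. The stored bits can now be read without knowing $\cS_1$.

Put $r_2=C\Lambda$ and $r_0=r_1+r_2$. Given $r_0$ positions, find a prime $p\le r_0^4$ modulo which they are distinct, as in the proof of Theorem~\ref{thm:clean}. Choose $\theta\le p$ so that exactly $r_2$ of them have residue less than $\theta$. By Theorem~\ref{thm:clean}, store the target value in the subword formed by all cells of residue less than $\theta$. The numbers $p,\theta$ and the header take at most
\[
8\log r_0+C_1\log r_2+O(1)\le a\log\log N
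\]
bits. Store these as above, with $\cS_1$ the other $r_1$ given positions. This does not change the subword, and it makes the total weight odd.

The map $\phi$ reverses the two steps, and returns zero if parsing fails. Every search is over $\poly(\log N)$ candidates, and Theorem~\ref{thm:clean} is used with $k=O(\log N)$. So the running time is $L\poly(\log N)$.
\end{proof}

\begin{proof}[Proof of Claim~\ref{clm:const}]
We use concatenation along an expander, in the spirit of \cite{AEL}. Let $\eta$ be given by (T1) for $R=0.999$. Choose constants $\lambda>0$ and $B$, a multiple of $1000$, such that
\[
10^6(\lambda^2+1/B)+2^{-B/1000}\le\eta .
\]
Let $b$ be the largest square with $(B+1)b\le N$, and fix $B+1$ disjoint intervals of $b$ cells. They cover all but $O(\sqrt N)$ cells. \emph{Reserve} the interval with the fewest frozen cells. Its frozen fraction is at most $0.221$, and so is the frozen fraction $\bar\rho$ of the union of the other intervals. Number those intervals $1,\dots,B$.

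Take the permutations from (T3), and choose $i_1,\dots,i_B\in[\Delta]$ independently and uniformly. For $v\in[b]$, let block $v$ consist of cell $\pi_{i_j}(v)$ of interval $j$, for each $j\in[B]$. The blocks are disjoint. Let $X$ be the frozen fraction of a uniformly random block $v$.

Given $v$, the variance of $X$ is at most $1/B$. By (T3), applied to the average of the indicator functions of the frozen cells of the $B$ intervals, $\mathbb E_v(\mathbb E[X\mid v]-\bar\rho)^2\le\lambda^2$. Therefore
\[
\Pr[X>0.222]\le10^6(\lambda^2+1/B).
\]
Also choose a uniformly random $0.777B\times B$ matrix $T$. On a block with at least $0.778B$ free cells, $T$ fails to be onto on the free cells with probability at most $2^{-B/1000}$. So for some choice of $i_1,\dots,i_B$ and $T$, it fails on at most an $\eta$ fraction of the blocks.

Let $e$ specify the reserved interval, the indices $i_1,\dots,i_B$ and $T$. This takes a constant number $h_0-1$ of bits. The map $G^{(e)}$ applies $T$ to each block and multiplies the resulting $0.777Bb$ bits by the matrix of (T1). It is onto on $\F_2^\cS$, because the outputs of the blocks on which $T$ does not fail can be set freely while the other blocks are kept at zero. It has at least $0.999\cdot0.777Bb\ge0.775N$ rows, of which we keep $\lfloor0.775N\rfloor$.

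Let column $i$ of $G_0$ be a $1$ followed by the binary expansion of $i\bmod2^{h_0-1}$. A nontrivial combination of the rows of $G_0$ equals $1$ on at least $b/2-O(1)$ cells of the reserved interval, and hence on one of its free cells. So $G_0$ is onto on the space of vectors supported on the free cells of that interval. This space lies in $\F_2^\cS\cap\ker G^{(e)}$, and therefore the stack is onto on $\F_2^\cS$.
\end{proof}

\end{document}
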